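\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathpazo}
\usepackage[all]{xy}
\usepackage{hyperref}
\usepackage[left=2.6cm, right=2.6cm, top=3cm, bottom=3cm]{geometry}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Exa}[Def]{Examples}
\theoremstyle{plain}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem*{CNcon}{The coarse Novikov conjecture}

\def\IR{\mathbb R}
\def\IC{\mathbb C}
\def\IZ{\mathbb Z}
\def\IQ{\mathbb Q}
\def\IH{\mathbb H}
\def\IP{\mathbb P}
\def\O{\mathcal O}
\def\H{\mathcal H}
\def\E{\mathcal E}
\def\wK{\widetilde K}
\def\ch{\operatorname{ch}}
\def\im{\operatorname{im}}
\def\Aut{\operatorname{Aut}}
\def\ox{\otimes}

\title{Warped cones over isometric actions and the failure of the coarse Novikov conjecture}
\author{Claude}
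\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the coarse Novikov conjecture fails for the warped cone of an explicit isometric action of the free group $F_2$ on $\IC\IP^3$. More generally, for a finitely generated group $\Gamma$, the conjecture holds for the warped cones of all isometric actions of $\Gamma$ on closed manifolds if and only if every finite-dimensional unitary representation of $\Gamma$ has virtually abelian image. For a group with the Haagerup property which acts with spectral gap and freely outside its fixed point set, we compute the kernel of the coarse assembly map. It consists of the classes which are carried by the fixed point set and vanish in the orbit space of the closure of the group.
\end{abstract}

\tableofcontents

\section{Introduction}

The coarse Novikov conjecture is the large scale counterpart of the Novikov conjecture on higher signatures. For a metric space $X$ with bounded geometry, it asserts that the coarse assembly map
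$$\mu:KX_*(X)=\lim_{d\to\infty}K_*(P_d(X))\to K_*(C^*(X))$$
is injective, so that an elliptic operator with a nonzero class in coarse $K$-homology has nonzero higher index \cite{Roe93,HR95}. G.~Yu proved that $\mu$ is an isomorphism when $X$ coarsely embeds into Hilbert space \cite{Yu00}. Injectivity persists for many expanders. It holds when $X$ admits a fibred coarse embedding, in the sense of \cite{CWY13}, into Hilbert space (M.~Finn-Sell \cite{FS14}) or into an $\ell^p$-space (L.~Guo, Z.~Luo, Q.~Wang and Y.~Zhang \cite{GLWZ}). Counterexamples with bounded geometry appeared only recently, in two preprints of OpenAI \cite{OAI1,OAI2}. They are sequences of finite graphs constructed for that purpose, and they leave open what happens for the spaces on which the conjecture has traditionally been tested.

J.~Roe's warped cones \cite{Roe05} are one such class. An action of a finitely generated group $\Gamma$ on a closed manifold $M$ gives a metric space $\O_\Gamma(M)$, the open cone over $M$ with shortcuts along the orbits. If the action has spectral gap, averaging produces ghost projections \cite{DN19}, and $\mu$ can fail to be surjective \cite{KSV}. The known results on injectivity are positive. If $\Gamma$ has the Haagerup property and acts freely by isometries, then $\O_\Gamma(M)$ admits a fibred coarse embedding into Hilbert space \cite{SW21}, so $\mu$ is injective. Extending this to further groups and actions is a main application of \cite{GLWZ}.

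Our main theorem determines the groups for which the conjecture holds for all isometric actions.

\begin{Thm}\label{main}
For a finitely generated group $\Gamma$, the following are equivalent.
\begin{enumerate}
\item[(1)] For every isometric action of $\Gamma$ on a closed connected Riemannian manifold $M$, the coarse assembly map of $\O_\Gamma(M)$ is an isomorphism.
\item[(2)] For every such action, the coarse assembly map of $\O_\Gamma(M)$ is rationally injective.
\item[(3)] Every finite-dimensional unitary representation of $\Gamma$ has virtually abelian image.
\end{enumerate}
If (3) fails, then (2) fails for a linear action on a complex projective space.
\end{Thm}

Free groups, surface groups and all other groups which virtually surject onto $F_2$ violate (3). The counterexamples are explicit. Consider the following elements of $SU(2)$:
\begin{equation}\label{ab}
a=\frac15\begin{pmatrix}3+4i&0\\0&3-4i\end{pmatrix},\qquad b=\frac15\begin{pmatrix}3&4\\-4&3\end{pmatrix}.
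\end{equation}
We view $SU(2)$ as the upper left block of $U(n+1)$.

\begin{Thm}\label{example}
Let $n\geq3$ and let $\Gamma\leq U(n+1)$ be any finitely generated subgroup containing $a$ and $b$. Then the kernel of the coarse assembly map of $\O_\Gamma(\IC\IP^n)$ contains an element of infinite order. For $n=3$ one may take $\Gamma=\langle a,b\rangle\cong F_2$, or a free group $F_3$ which acts minimally and has a free orbit.
\end{Thm}

The element is the fundamental class of the cone over a projective line fixed by $a$ and $b$. This cone is a copy of $\IR^3$.

Corollary 1.2 in the July 2022 version of \cite{GLWZ} states the coarse Novikov conjecture for linearisable actions of groups acting properly on an $\ell^p$-space, provided that the action is free or has a dense free orbit; the second alternative is taken from \cite{WW17}. The action of $F_3$ above satisfies these hypotheses with $p=2$, so the second alternative has to be removed. The main theorem of \cite{GLWZ} and the case of free actions are not affected.

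Fixed points alone do not cause the failure. For semifree actions we can say exactly what does. In Section 2 we define a natural map $c$ from the reduced $K$-homology $\wK_*(M)$ to $KX_{*+1}(\O_\Gamma(M))$.

\begin{Thm}\label{kernel}
Let $\Gamma$ be a finitely generated group with the Haagerup property, acting isometrically on a closed connected Riemannian manifold $M$. Let $K$ be its closure in the isometry group and $F$ its fixed point set. Assume that $\emptyset\neq F\neq M$, that $\Gamma$ acts freely on $M\setminus F$, and that $\Gamma$ has spectral gap in $K$. Let $i:F\to M$ be the inclusion and $\pi:M\to M/K$ the projection. Then
$$\ker\mu=c\,\big(\im i_*\cap\ker\pi_*\big),$$
where $i_*$ and $\pi_*$ are the induced maps on reduced $K$-homology. If $K$ is connected, then $\ker\mu\ox\IQ$ is isomorphic, with a shift of parity, to the space of classes in $\widetilde H_*(M;\IQ)$ which come from $F$ and vanish in $M/K$.
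\end{Thm}

For instance, $\langle a,b\rangle$ acts semifreely on $\IH\IP^n$ with $\ker\mu\cong\IZ^{n-1}$, and semifreely on every sphere of dimension at least four with $\ker\mu=0$.

We now describe the ingredients of the proofs. The Rips complexes of a warped cone see finitely many elements of $\Gamma$ at a time, whereas a spectral gap lets the Roe algebra see the compact group $K$. Averaging over $K$ gives a homomorphism $\Theta$ which is not induced by a coarse map, and which makes the following diagram commute:
$$\xymatrix{K_*(C^*(\O F))\ar[r]\ar[dr]&K_*(C^*(\O(M/K)))\ar[d]^{\Theta_*}\\&K_*(C^*(\O_\Gamma(M))).}$$
So a cycle in $F$ which bounds in $M/K$ has index zero. This step adapts the transfer through finite fibres of \cite{OAI1} to the orbits of a compact group. The averaging projection is that of \cite{DN19}, and the use of such projections against assembly maps goes back to \cite{HLS02}.

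The second ingredient shows that the cycle survives in coarse $K$-homology. We prove that every invariant closed form on $M$ gives a cocycle on every Rips complex of $\O_\Gamma(M)$, whatever the stabilizers are. Invariant forms need not descend to $M/K$, and this discrepancy is the source of the kernel. For $\IC\IP^n$ the form is the Fubini--Study form.

Finally, to bound the kernel from above, we double the complement of a tubular neighbourhood of $F$. This gives a free action, to which the theorems of \cite{FS14,GLWZ} apply.

We do not compute the kernel for arbitrary isometric actions, and our examples say nothing about box spaces or about the maximal assembly map.

The paper is organized as follows. Section 2 recalls the conjecture, warped cones and the results we use. In Section 3 we prove the non-vanishing theorem for invariant forms. In Section 4 we construct $\Theta$. In Section 5 we prove Theorem \ref{kernel}. In Section 6 we study projective spaces and prove Theorems \ref{example} and \ref{main}.

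\section{The coarse Novikov conjecture}

Let $X$ be a proper metric space. We say that $X$ has bounded geometry if it contains a net $Z$ in which, for each $R$, the balls of radius $R$ have uniformly bounded cardinality. An $X$-module is a separable Hilbert space with a non-degenerate representation of $C_0(X)$.

The Roe algebra $C^*(X)$ is the norm closure of the locally compact operators of finite propagation on an ample $X$-module. Up to isomorphism, it can be formed on $\ell^2(Z)\ox\H$, where $\H$ is a separable infinite-dimensional Hilbert space. There it is the closure of the bounded $Z\times Z$ matrices of finite propagation with compact entries. The algebra formed on an arbitrary $X$-module embeds in $C^*(X)$ by adding an ample module.

Let $P_d(Z)$ be the Rips complex of $Z$ at scale $d$, and put $KX_*(X)=\lim_{d\to\infty}K_*(P_d(Z))$, where $K_*$ is locally finite $K$-homology. Higher indices define the coarse assembly map $\mu:KX_*(X)\to K_*(C^*(X))$.

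\begin{CNcon}
For a proper metric space $X$ with bounded geometry, $\mu$ is injective.
\end{CNcon}

A partition of unity gives a proper map $\kappa:X\to P_d(Z)$ for large $d$, and hence the coarsening map $\kappa_*:K_*(X)\to KX_*(X)$. It is natural for continuous coarse maps. We use the following standard properties; see \cite{HRY93,HR95,WY20,BE20}.

\begin{Pro}\label{standard}
\begin{enumerate}
\item[(1)] Both $KX_*(X)$ and $K_*(C^*(X))$ are functorial for coarse maps, and $\mu$ is natural.
\item[(2)] Let $X=A\cup B$ be coarsely excisive: for every $R$, the points within distance $R$ of both $A$ and $B$ lie within bounded distance of $A\cap B$. Then both theories have Mayer--Vietoris sequences, and $\mu$ is compatible with them.
\item[(3)] Let $\ell:X\to[0,\infty)$ be Lipschitz and let $h:\{(x,s)\in X\times[0,\infty)\mid s\leq\ell(x)\}\to X'$ be a coarse map. Then $x\mapsto h(x,0)$ and $x\mapsto h(x,\ell(x))$ induce the same map on $KX_*$.
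\end{enumerate}
\end{Pro}

\subsection{Warped cones and isometric actions}

Let $Y$ be a compact metric space, rescaled to have diameter at most $1$. The open cone $\O Y$ is $Y\times[0,\infty)$, with $Y\times\{0\}$ collapsed to a point and with the metric
$$d\big((y,t),(y',t')\big)=|t-t'|+\min\{t,t'\}\,d(y,y').$$
Lipschitz maps of compact spaces induce continuous coarse maps of cones. If $Y$ is a closed subset of a closed Riemannian manifold, then $\O Y$ is bi-Lipschitz equivalent to a subset of a Euclidean space, and has bounded geometry. If a compact group $H$ acts isometrically on such a $Y$, then $\O(Y/H)$ has bounded geometry as well, because $\O Y\to\O(Y/H)$ maps balls onto balls.

Adding a copy of $Y$ at infinity compactifies $\O Y$ to a contractible space. So the boundary map $\partial:K_{j+1}(\O Y)\to\wK_j(Y)$ is an isomorphism. We set
$$c_Y=\kappa_*\circ\partial^{-1}:\wK_j(Y)\to KX_{j+1}(\O Y).$$
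This map is natural for Lipschitz maps.

\begin{Pro}[\cite{Roe93,HR95}]\label{cones}
Let $Y$ be a compact metric space whose cone has bounded geometry.
\begin{enumerate}
\item[(1)] The map $\mu\circ c_Y$ is injective.
\item[(2)] If $Y$ is a closed submanifold of a Riemannian manifold, then $c_Y$ is an isomorphism.
\end{enumerate}
\end{Pro}

In (1), a left inverse is the boundary map $K_{j+1}(C^*(\O Y))\to\wK_j(Y)$ associated with the corona $Y$.

\begin{Def}[\cite{Roe05}]
Let $\Gamma$ be a finitely generated group with word length $|\cdot|$, acting isometrically on $Y$. It acts on $\O Y$ by $\gamma(y,t)=(\gamma y,t)$. The \emph{warped cone} $\O_\Gamma(Y)$ is $\O Y$ with the metric
$$d_\Gamma(x,x')=\min_{\gamma\in\Gamma}\big(|\gamma|+d(x,\gamma x')\big).$$
\end{Def}

For isometric actions this is the greatest metric below $d$ in which the generators move points by at most $1$, so it is Roe's warped metric. Keeping the levels $t<1$ does not change the coarse type. A $d_\Gamma$-ball of radius $R$ is covered by a bounded number of $d$-balls of radius $R$, so $\O_\Gamma(Y)$ has bounded geometry whenever $\O Y$ does. If $Y'\subset Y$ is closed and invariant, then $\O_\Gamma(Y')$ is a metric subspace of $\O_\Gamma(Y)$. The identity $\O Y\to\O_\Gamma(Y)$ is a coarse map, and composing it with $c_Y$ defines
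$$c:\wK_j(Y)\to KX_{j+1}(\O_\Gamma(Y)).$$

\begin{Thm}[\cite{SW21,FS14,GLWZ}]\label{free}
Let $\Gamma$ be a finitely generated group with the Haagerup property, acting freely and isometrically on a closed Riemannian manifold $N$. Then the coarse assembly map of $\O_\Gamma(N)$ is injective.
\end{Thm}

Indeed, by the Mostow--Palais theorem $N$ embeds equivariantly in an orthogonal representation; if $N$ is disconnected, we use the metric induced by this embedding. So the action is linearisable in Hilbert space, and $\O_\Gamma(N)$ admits a fibred coarse embedding into Hilbert space by \cite{SW21}. Injectivity follows from \cite{FS14} or \cite[Theorem 1.1]{GLWZ}.

\begin{Def}
Let $H$ be a compact group. A finitely generated group $\Lambda$, with a homomorphism $\Lambda\to H$, has \emph{spectral gap in $H$} if its action by left translation on the orthogonal complement of the constants in $L^2(H)$ has no almost invariant vectors.
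\end{Def}

\begin{Thm}[\cite{BG08,BdS16}]\label{gap}
Let $H$ be a connected compact simple Lie group and $\Lambda\leq H$ a finitely generated dense subgroup. Suppose that, in some basis of the Lie algebra, the matrices $\operatorname{Ad}\lambda$, $\lambda\in\Lambda$, have algebraic entries. Then $\Lambda$ has spectral gap in $H$.
\end{Thm}

Up to sign, the matrices \eqref{ab} are the squares of two of the three free generators of \cite{LPS86}. Hence they generate a free group of rank two. It is dense in $SU(2)$, and it has spectral gap by Theorem \ref{gap}.

\section{A non-vanishing theorem for invariant forms}

Throughout this section, $\Gamma$ is a finitely generated group acting isometrically on a closed connected Riemannian manifold $M$. We make no assumption on the stabilizers.

\begin{Thm}\label{survive}
Let $\beta\in\wK_k(M)$, where $k\geq1$. Suppose that $\langle[\omega],\ch\beta\rangle\neq0$ for some $\Gamma$-invariant closed $k$-form $\omega$ on $M$. Then $c(\beta)$ has infinite order in $KX_{k+1}(\O_\Gamma(M))$.
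\end{Thm}

Far from the apex, the vertices of a Rips simplex can be moved close to one another by short elements of $\Gamma$. We would like to integrate $\omega$ over the resulting small simplex. Near a point with nontrivial stabilizer these elements are not unique, and different choices give different integrals. We resolve the ambiguity by coning at fixed points.

\subsection{A chain map to the coinvariants}

\begin{Lem}\label{fixed}
For all $L,r>0$ there is $\delta>0$ with the following property. For every $y\in M$, the elements $h\in\Gamma$ with $|h|\leq L$ and $d(hy,y)\leq\delta$ have a common fixed point within distance $r$ of $y$.
\end{Lem}

\begin{proof}
Otherwise there are counterexamples $y_n$ for $\delta=1/n$. After passing to a subsequence, $y_n$ converges to a point $y$, and the finite set of elements $h$ in question does not depend on $n$. These elements all fix $y$, which is a contradiction for large $n$.
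\end{proof}

Let $C_j$ be the real vector space whose basis is the set of all tuples $(y_0,\dots,y_j)$ in $M$, with the boundary $\partial=\sum_p(-1)^p\partial_p$, where $\partial_p$ omits $y_p$. We consider two subcomplexes.
\begin{itemize}
\item $C^\varepsilon_*$ is spanned by the tuples of diameter at most $\varepsilon$. We write $(C^\varepsilon_*)_\Gamma$ for its quotient by the span of the chains $\gamma\tau-\tau$.
\item $C_*(R,\eta)$ is spanned by the tuples such that, for all $p$ and $q$, there is $\gamma\in\Gamma$ with $|\gamma|\leq R$ and $d(y_p,\gamma y_q)\leq\eta$.
\end{itemize}

\begin{Pro}\label{chain}
For all $R,\varepsilon>0$ and $m\geq1$, there exist $\eta\in(0,\varepsilon/4]$ and a chain map
$$\phi:C_j(R,\eta)\to(C^\varepsilon_j)_\Gamma,\qquad 0\leq j\leq m,$$
which sends every tuple of diameter at most $\eta$ to its own class.
\end{Pro}

\begin{proof}
Put $L_j=3jR$ and $r_m=\varepsilon/4$. By Lemma \ref{fixed}, we can choose $r_{m-1},\dots,r_0>0$ in turn so that $4r_{j-1}\leq r_j$ and the following holds.
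\begin{itemize}
\item[$(*)$] For each $y\in M$, the elements $h$ with $|h|\leq L_j$ and $d(hy,y)\leq4r_{j-1}$ have a common fixed point in the closed ball $B(y,r_j)$.
\end{itemize}
Set $\eta=r_0$. For each basis tuple $(y,y')$ of $C_1(R,\eta)$, choose $g(y,y')\in\Gamma$ of length at most $R$ with $d(y,g(y,y')y')\leq\eta$. We take $g(y,y')=1$ if $d(y,y')\leq\eta$. When a tuple $(y_0,\dots,y_j)$ is fixed, we abbreviate $g_{pq}=g(y_p,y_q)$.

Let $N(y;L,r)$ be the span of the chains $h\tau-\tau$, where $|h|\leq L$, $d(hy,y)\leq r$, and $\tau$ is a tuple in $B(y,r)$. Since the action is isometric,
\begin{equation}\label{conj}
g(y,y')\,N(y';L,r)\subset N(y;L+2R,r+2\eta).
\end{equation}

By induction on $j$, we assign to each basis tuple $\sigma=(y_0,\dots,y_j)$ of $C_j(R,\eta)$ a chain $\psi(\sigma)\in C_j$ whose vertices lie in $B(y_0,r_j)$. For $j\geq1$ we require
\begin{equation}\label{ind}
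\partial\psi(\sigma)-b(\sigma)\in N(y_0;L_j,r_j),\quad\text{where}\quad b(\sigma)=g_{01}\psi(\partial_0\sigma)+\sum_{p\geq1}(-1)^p\psi(\partial_p\sigma).
\end{equation}
If $\sigma$ has diameter at most $\eta$, we put $\psi(\sigma)=\sigma$. Its faces are then of the same kind, so $b(\sigma)=\partial\sigma$ and \eqref{ind} holds. This covers $j=0$. For $j=1$ we put $\psi(\sigma)=(y_0,g_{01}y_1)$, which agrees with the previous choice.

Now let $j\geq2$, and let $\sigma$ have diameter greater than $\eta$. The vertices of $b(\sigma)$ lie in $B(y_0,2r_{j-1})$. By \eqref{conj} and the induction hypothesis, $\partial b(\sigma)$ is congruent, modulo $N(y_0;L_j,4r_{j-1})$, to
$$g_{01}b(\partial_0\sigma)+\sum_{p\geq1}(-1)^pb(\partial_p\sigma).$$
Expand this sum. The terms which omit two vertices other than $y_0$ cancel in pairs. So do the terms which omit $y_0$ and $y_p$ with $p\geq2$, since both carry the factor $g_{01}$. What remains is
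$$(g_{01}g_{12}-g_{02})\,\psi(y_2,\dots,y_j)=(h-1)\,g_{02}\,\psi(y_2,\dots,y_j),\qquad h=g_{01}g_{12}g_{02}^{-1}.$$
Here $|h|\leq3R$ and $d(hy_0,y_0)\leq3\eta$, and the vertices of $g_{02}\psi(y_2,\dots,y_j)$ lie in $B(y_0,r_{j-2}+\eta)$. Hence
$$\partial b(\sigma)\in N(y_0;L_j,4r_{j-1}).$$

Let $x\in B(y_0,r_j)$ be a common fixed point given by $(*)$. Write $x*\tau$ for the tuple $\tau$ with $x$ inserted in front, and put $\psi(\sigma)=x*b(\sigma)$. Then
$$\partial\psi(\sigma)-b(\sigma)=-x*\partial b(\sigma).$$
Every $h$ occurring in the definition of $N(y_0;L_j,4r_{j-1})$ fixes $x$, so $x*(h\tau-\tau)=h(x*\tau)-x*\tau$. Thus $x*\partial b(\sigma)\in N(y_0;L_j,r_j)$, which proves \eqref{ind}.

All tuples occurring in $\psi(\sigma)$ and in \eqref{ind} have diameter at most $\varepsilon$. Let $\phi(\sigma)$ be the class of $\psi(\sigma)$ in $(C^\varepsilon_j)_\Gamma$. There $b(\sigma)$ represents $\phi(\partial\sigma)$ and $N(y_0;L_j,r_j)$ vanishes, so $\phi$ is a chain map.
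\end{proof}

\subsection{Cocycles on the Rips complexes}

\begin{proof}[Proof of Theorem \ref{survive}]
Fix $\varepsilon>0$ so small that every tuple of diameter at most $\varepsilon$ spans a smooth simplex by the Riemannian centre of mass. This construction is compatible with faces and with isometries. Integrating $\omega$ over these simplices gives a cocycle $a_\omega$ on $C^\varepsilon_*$ which represents $[\omega]$ in Alexander--Spanier cohomology. Since $\omega$ is invariant, $a_\omega$ descends to $(C^\varepsilon_*)_\Gamma$.

Let $Z$ be a maximal $1$-separated subset of $(\O M,d)$. It is also a net in $\O_\Gamma(M)$. A partition of unity subordinate to the $d$-balls of radius $2$ around the points of $Z$ gives a proper map $\kappa:\O M\to P_4(Z,d)$. For $R\geq4$, let $P=P_R(Z,d_\Gamma)$, which contains $P_4(Z,d)$. The class $c(\beta)$ is represented by $\kappa_*\partial^{-1}\beta\in K_{k+1}(P)$. It suffices to construct, for each such $R$, a homomorphism $K_{k+1}(P)\to\IR$ which is nonzero on this element.

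Take $\eta$ and $\phi$ from Proposition \ref{chain} with $m=k+1$. Choose $T>R$ with $R/(T-R)\leq\eta$. Let $W\subset P$ be the finite subcomplex spanned by the vertices $(y,t)$ with $|t-T|\leq R$. If $(y_p,t_p)$, $0\leq p\leq j$, lie in a simplex of $W$, then $(y_0,\dots,y_j)\in C_j(R,\eta)$. Therefore $a=a_\omega\circ\phi$ is a $k$-cocycle on the ordered simplices of $W$. On a simplex of $W\cap P_4(Z,d)$ the points $y_p$ have diameter at most $\eta$, so there $a=a_\omega$.

Define $u(y,t)=1$ for $t\geq T$ and $u(y,t)=0$ for $t<T$. Every simplex of $P$ on whose vertices $u$ is not constant lies in $W$. Hence the cochain $\delta u\smile a$ on $W$, extended by zero, is a finitely supported cocycle on $P$. Let $\xi\in H^{k+1}_c(P;\IR)$ be its class.

On $P_4(Z,d)$ this cocycle is $\delta u\smile a_\omega$. Near the level $T$ the cone is $M\times\IR$, and $\kappa$ is approximated on a fine triangulation by moving each vertex to a nearest point of $Z$. For large $T$ this moves the $M$-coordinates arbitrarily little, so the pullback of $a_\omega$ still represents $[\omega]$. It follows that $\kappa^*\xi$ is the product of $[\omega]$ with a generator of $H^1_c(\IR)$. Up to sign, this is the image of $[\omega]$ under the coboundary isomorphism $\widetilde H^k(M;\IR)\to H^{k+1}_c(\O M;\IR)$.

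The Chern character identifies $K^*(P)\ox\IR$ with $H^*_c(P;\IR)$. So $\xi$ defines a homomorphism $K_{k+1}(P)\to\IR$, naturally with respect to proper maps. Its value on $\kappa_*\partial^{-1}\beta$ is $\pm\langle[\omega],\ch\beta\rangle\neq0$.
\end{proof}

\begin{Cor}\label{injective}
If the closure of $\Gamma$ in the isometry group of $M$ is connected, then the map $c:\wK_*(M)\to KX_{*+1}(\O_\Gamma(M))$ is rationally injective.
\end{Cor}

\begin{proof}
By averaging over the closure, every real cohomology class of $M$ is represented by an invariant form.
\end{proof}

\section{The averaging homomorphism}

We keep $\Gamma$ and $M$ as in Section 3, and fix the following data:
\begin{itemize}
\item a finitely generated subgroup $\Lambda\leq\Gamma$ and a closed $\Lambda$-invariant subset $Y\subset M$;
\item a compact metrizable group $H$ acting continuously and isometrically on $Y$, with a homomorphism $\Lambda\to H$ which induces the action of $\Lambda$ on $Y$, such that $\Lambda$ has spectral gap in $H$;
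\item a nonempty closed subset $F\subset Y$ which is fixed pointwise by $H$.
\end{itemize}
Let $i:F\to M$ be the inclusion and $q:F\to Y/H$ the projection, which is an isometric embedding. We use the same letters for the coarse maps $\O F\to\O_\Gamma(M)$ and $\O F\to\O(Y/H)$.

The next proposition is a version for compact orbits of the transfer through finite fibres in \cite{OAI1}. Using a copy of $L^2(H)$ for every orbit lets us treat all orbit types at once.

\begin{Pro}\label{transfer}
There is a $*$-homomorphism $\Theta:C^*(\O(Y/H))\to C^*(\O_\Gamma(M))$ such that
$$\Theta_*\circ q_*=i_*:K_*(C^*(\O F))\to K_*(C^*(\O_\Gamma(M))).$$
\end{Pro}

\begin{proof}
Choose a maximal $1$-separated subset $Z_F$ of $\O F$, and extend it to a maximal $1$-separated subset $Z$ of $\O(Y/H)$. For each $z\in Z$ choose a point $x_z\in\O Y$ over $z$. Let
$$\E=\ell^2(Z)\ox L^2(H)\ox\H,$$
where $H$ carries its Haar probability measure. We make $\E$ into an $\O_\Gamma(M)$-module by $(f\zeta)(z,h)=f(hx_z)\zeta(z,h)$. Define an isometry
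$$V:\ell^2(Z)\ox\H\to\E,\qquad V(\delta_z\ox v)=\delta_z\ox1\ox v,$$
and put $\Theta(T)=VTV^*$. We must show that $\Theta(T)$ lies in the Roe algebra of $\E$. It suffices to treat a bounded matrix $T=(T_{zz'})$ with compact entries and propagation at most $R$.

\emph{Step 1: lifting $T$.} When $d(z,z')\leq R$, choose $k_{zz'}\in H$ with $d(x_z,k_{zz'}x_{z'})=d(z,z')$. Let $\rho$ be the right regular representation, $(\rho(k)f)(h)=f(hk)$. Define $\widetilde T$ on $\E$ by the matrix
$$\widetilde T_{zz'}=\rho(k_{zz'})\ox T_{zz'}.$$
Its entries are uniformly bounded. By bounded geometry, the number of nonzero entries in each row and column is uniformly bounded, so $\widetilde T$ is bounded. The entry $\widetilde T_{zz'}$ connects the point $hk_{zz'}x_{z'}$ with the point $hx_z$. These are at distance at most $R$, since $H$ acts isometrically. So $\widetilde T$ has propagation at most $R$. Let $P=VV^*$ be the projection onto the functions which are constant in $h$. As $\rho$ fixes the constants,
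$$VTV^*=P\widetilde TP.$$

\emph{Step 2: local compactness.} For each $z$, choose a finite Borel partition of $H$ into sets $B$ such that $Bx_z$ has diameter at most $1$. Let $E_z$ be the corresponding conditional expectation on $L^2(H)$, and let $E=\bigoplus_zE_z\ox1$. Then $E$ has propagation at most $1$ and $PE=P$. Each $E_z$ has finite rank, so the entries of $E\widetilde T$ are compact. A bounded subset of $\O_\Gamma(M)$ has bounded $t$-coordinate, and so meets only finitely many of the orbits $Hx_z$. Hence $E\widetilde T$ is locally compact and has finite propagation.

\emph{Step 3: approximating $P$.} Left translation by $\lambda\in\Lambda$ on $L^2(H)$ connects $hx_z$ with $\lambda hx_z$. It therefore has propagation at most $|\lambda|$ on $\E$, for the warped metric. Let $S$ be a finite symmetric generating set of $\Lambda$, and let
$$A=\frac12+\frac1{2|S|}\sum_{\lambda\in S}\lambda.$$
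By the spectral gap, $A^n\to P$ in norm. The operators $A^nE\widetilde TA^n$ are locally compact and have finite propagation, and they converge in norm to $PE\widetilde TP=VTV^*$. This proves that $\Theta$ takes values in the Roe algebra.

Finally, if $z\in Z_F$, then $hx_z=x_z$ for all $h\in H$. So the restriction of $V$ to $\ell^2(Z_F)\ox\H$ is a covering isometry for $i$. The inclusion of $\ell^2(Z_F)\ox\H$ in $\ell^2(Z)\ox\H$ is a covering isometry for $q$. Hence $\Theta_*\circ q_*=i_*$.
\end{proof}

\begin{Cor}\label{vanish}
If $\beta\in\wK_*(F)$ vanishes in $\wK_*(Y/H)$, then $\mu(c(i_*\beta))=0$ in $K_{*+1}(C^*(\O_\Gamma(M)))$.
\end{Cor}

\begin{proof}
By naturality and Proposition \ref{transfer},
$$\mu(c(i_*\beta))=i_*\mu(c_F\beta)=\Theta_*q_*\mu(c_F\beta)=\Theta_*\mu\big(c_{Y/H}(q_*\beta)\big)=0.\qedhere$$
\end{proof}

\section{Reduction to the fixed point set}

In this section we assume the hypotheses of Theorem \ref{kernel}. For a closed invariant set $A$ we write $X_A=\O_\Gamma(A)$, and we put $X=X_M$. Note that $X_F=\O F$.

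\begin{Pro}\label{reduction}
The kernel of $\mu:KX_*(X)\to K_*(C^*(X))$ lies in the image of $KX_*(\O F)$.
\end{Pro}

\begin{proof}
The set $F$ is the fixed point set of the compact group $K$, so it is a closed submanifold. Let $U$ be a closed metric tubular neighbourhood of $F$, let $N=\partial U$, and let $V$ be the closure of $M\setminus U$. These sets are $K$-invariant. Let $D=V_+\cup_NV_-$ be the double of $V$, with a $K$-invariant Riemannian metric. Each half $V_\pm$ is equivariantly bi-Lipschitz equivalent to $V$. The group $\Gamma$ acts freely on the closed manifolds $N$ and $D$. By Theorem \ref{free}, the assembly maps of $X_N$ and $X_D$ are injective.

The decompositions $X=X_U\cup X_V$ and $X_D=X_{V_+}\cup X_{V_-}$ are coarsely excisive. Indeed, the warped distance to an invariant set equals the unwarped distance, and a geodesic from one piece to the other crosses $N$. We name the inclusions as follows:
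$$j_U:X_N\to X_U,\quad j_V:X_N\to X_V,\quad i_U:X_U\to X,\quad i_V:X_V\to X,\quad i_\pm:X_V\to X_D.$$
We use the same letters for the induced maps.

Let $\alpha\in KX_*(X)$ satisfy $\mu(\alpha)=0$. Its Mayer--Vietoris boundary lies in the kernel of the assembly map of $X_N$, so it vanishes. Thus
$$\alpha=i_U\alpha_U+i_V\alpha_V$$
for some $\alpha_U\in KX_*(X_U)$ and $\alpha_V\in KX_*(X_V)$. By exactness of the sequence for Roe algebras, $\mu(\alpha_V)=j_Vx$ for some $x\in K_*(C^*(X_N))$. Since $i_+j_V=i_-j_V$, we obtain
$$\mu(i_+\alpha_V-i_-\alpha_V)=i_+j_Vx-i_-j_Vx=0.$$
Injectivity for $X_D$ gives $i_+\alpha_V-i_-\alpha_V=0$. By exactness of the sequence for $KX_*(X_D)$, there is $\alpha_N\in KX_*(X_N)$ with $\alpha_V=j_V\alpha_N$. Therefore $\alpha=i_U(\alpha_U+j_U\alpha_N)$ comes from $X_U$.

It remains to see that $KX_*(\O F)\to KX_*(X_U)$ is onto. For $s\in[0,1]$, let $r_s:U\to U$ multiply the normal coordinate by $s$. The map $(y,s)\mapsto r_s(y)$ is Lipschitz and commutes with $\Gamma$. For $0\leq s\leq t$ and $0\leq s'\leq t'$ with $t,t'>0$, we have
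$$\min\{t,t'\}\,\Big|\frac st-\frac{s'}{t'}\Big|\leq|s-s'|+|t-t'|.$$
Hence $h((y,t),s)=(r_{s/t}(y),t)$ is a coarse map from $\{((y,t),s)\in X_U\times[0,\infty)\mid s\leq t\}$ to $X_U$. By Proposition \ref{standard}(3), the identity of $KX_*(X_U)$ is induced by $r_0$, which factors through $\O F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kernel}]
Put $q=\pi\circ i$, so that $\im i_*\cap\ker\pi_*=i_*(\ker q_*)$. Corollary \ref{vanish}, applied with $\Lambda=\Gamma$, $Y=M$ and $H=K$, shows that $c(i_*(\ker q_*))\subset\ker\mu$.

Conversely, let $\alpha\in\ker\mu$. By Propositions \ref{reduction} and \ref{cones}(2), we have $\alpha=c(i_*\beta)$ for some $\beta\in\wK_*(F)$. The projection $\pi$ induces a proper $1$-Lipschitz map $X\to\O(M/K)$. Applying it, we find
$$0=\pi_*\mu(\alpha)=\mu\big(c_{M/K}(q_*\beta)\big).$$
By Proposition \ref{cones}(1), $q_*\beta=0$. This proves the formula for $\ker\mu$.

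If $K$ is connected, then $c$ is rationally injective by Corollary \ref{injective}. The spaces $F$, $M$ and $M/K$ are finite CW complexes, so the Chern character gives the last statement.
\end{proof}

\begin{Exa}
Identify $SU(2)$ with the group of unit quaternions, and let $\Gamma=\langle a,b\rangle$. In what follows $\Gamma$ could be any finitely generated dense subgroup with algebraic entries, since countable subgroups of $SU(2)$ have the Haagerup property \cite{GHW05}.

(1) Let $SU(2)$ act on $\IH\IP^n$ by $g[q_0:q_1:\dots:q_n]=[gq_0:q_1:\dots:q_n]$. The fixed point set $F$ consists of $\IH\IP^{n-1}=\{q_0=0\}$ and the point $[1:0:\dots:0]$, and the action is free elsewhere. An orbit is determined by the ratio of $|q_0|$ to $|(q_1,\dots,q_n)|$ and by the point $[q_1:\dots:q_n]$. So the orbit space is the cone over $\IH\IP^{n-1}$, which is contractible. By Theorem \ref{kernel}, $\ker\mu=c(\im i_*)$. Here $\im i_*\cong\IZ^{n-1}$, and $c$ is injective on it by Corollary \ref{injective}. Thus $\ker\mu\cong\IZ^{n-1}$, concentrated in odd degree.

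(2) Let $SU(2)$ act on the unit sphere of $\IH\oplus\IR^{m+1}$, $m\geq0$, by left multiplication on $\IH$. The action is free outside the fixed sphere $S^m$, which is null-homotopic in $S^{m+4}$. So $\im i_*=0$, and the coarse Novikov conjecture holds for $\O_\Gamma(S^{m+4})$.
\end{Exa}

\section{Projective spaces and proof of the main theorem}

\begin{Pro}\label{projective}
Let $W$ be a finite-dimensional unitary representation of a finitely generated group $\Gamma$, and let $\Lambda\leq\Gamma$ be a finitely generated subgroup. Suppose that $W$ contains an orthogonal sum $W_1\oplus\IC^2$ of $\Lambda$-invariant subspaces such that
\begin{enumerate}
\item[(1)] $\Lambda$ acts trivially on $\IC^2$;
\item[(2)] the closure $H$ of the image of $\Lambda$ in $U(W_1)$ is connected and nontrivial, and $\Lambda$ has spectral gap in $H$.
\end{enumerate}
Then the kernel of $\mu:KX_1(\O_\Gamma(\IP(W)))\to K_1(C^*(\O_\Gamma(\IP(W))))$ contains an element of infinite order.
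\end{Pro}

\begin{proof}
Give $M=\IP(W)$ the Fubini--Study metric. Let $Y=\IP(W_1\oplus\IC^2)$ and $F=\IP(\IC^2)\cong S^2$. The group $H$ acts isometrically on $Y$ and fixes $F$ pointwise. Let $\beta$ generate $\wK_0(F)\cong\IZ$. Its Chern character is $\pm[F]$. The Fubini--Study form is $\Gamma$-invariant and has nonzero integral over $F$. By Theorem \ref{survive}, $c(i_*\beta)$ has infinite order.

By Corollary \ref{vanish}, it remains to show that $q:F\to Y/H$ is null-homotopic. A maximal torus of $H$ is nontrivial and acts faithfully on $W_1$. So there is a unit vector $v\in W_1$ on which it acts by a nontrivial character. Then $e^{i\theta}v\in Hv$ for every $\theta\in\IR$. For a unit vector $w\in\IC^2$ and $s\in[0,\pi/2]$, consider the orbit
$$q_s(w)=H\cdot[\,\sin s\cdot v:\cos s\cdot w\,]\in Y/H.$$
We have
$$[\,\sin s\cdot v:\cos s\cdot e^{i\theta}w\,]=[\,\sin s\cdot e^{-i\theta}v:\cos s\cdot w\,],$$
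so $q_s(w)$ depends only on $s$ and on $[w]\in F$. Thus $q_s$ is a homotopy from $q_0=q$ to the constant map $q_{\pi/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Apply Proposition \ref{projective} with $W=\IC^{n+1}$, $\Lambda=\langle a,b\rangle$ and $H=SU(2)$. Here $W_1$ is spanned by the first two coordinate vectors and $\IC^2$ by the next two.

It remains to find the minimal action of $F_3$. We claim that, for almost every $g\in SU(4)$, the homomorphism $\Lambda*\langle g\rangle\to PU(4)$ is injective and has dense image.

For injectivity, fix a nontrivial element of the free product. It is conjugate to a nontrivial element of $\Lambda$, to a nontrivial power of $g$, or to a word
$$w(g)=\lambda_1g^{m_1}\cdots\lambda_kg^{m_k},\qquad\lambda_j\in\Lambda\setminus\{1\},\quad m_j\neq0.$$
The nontrivial elements of $\Lambda$ are not scalar, since they have the eigenvalue $1$. So only the last case needs an argument. As the $\lambda_j$ are not scalar, there is $u\in SL_4(\IC)$ such that the four corner entries of every $u^{-1}\lambda_ju$ are nonzero. Put $g_s=u\operatorname{diag}(s,1,1,s^{-1})u^{-1}$. As $s\to\infty$, the matrices $s^{-\sum|m_j|}w(g_s)$ converge to a matrix of rank one. So $w(g)$ is not scalar for some $g\in SL_4(\IC)$. Since $SU(4)$ is Zariski dense in $SL_4(\IC)$, the matrix $w(g)$ is not scalar for almost every $g\in SU(4)$.

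For density, fix a nonzero element $\zeta$ of $\mathfrak{su}(2)$. For almost every $g$, the powers of $g$ are dense in a maximal torus, and all off-diagonal entries of $\zeta$ in an eigenbasis of $g$ are nonzero. The complexified Lie algebra of the closure of $\langle\Lambda,g\rangle$ contains $\zeta$ and is invariant under this torus. It therefore contains every root space, and the closure is $SU(4)$.

For such a $g$, the group $\Gamma=\langle a,b,g\rangle\cong F_3$ acts minimally on $\IC\IP^3$. Each nontrivial element fixes a null set, so almost every orbit is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (1) implies (2).

Assume (3), and let $\Gamma$ act isometrically on $M$. The isometry group of $M$ is a compact Lie group, and so embeds in a unitary group. Hence the image of $\Gamma$ in it is virtually abelian. The warped cone depends only on this image. By \cite{Roe05}, the warped cone of a smooth action of an amenable group on a closed manifold has property A. By \cite{Yu00}, its coarse assembly map is an isomorphism. So (3) implies (1).

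Now suppose that some finite-dimensional unitary representation of $\Gamma$ has an image which is not virtually abelian. Let $K$ be the closure of the image. Its identity component is not abelian, so $\mathfrak s=[\mathfrak k,\mathfrak k]$ is a nonzero compact semisimple Lie algebra. The adjoint action gives a homomorphism $\rho:\Gamma\to\Aut(\mathfrak s)$, and the closure of $\rho(\Gamma)$ contains the identity component $G$ of $\Aut(\mathfrak s)$.

The pairs which generate a dense subgroup of a compact connected semisimple Lie group form a nonempty open set \cite{Fie99}. So there are $\gamma_1,\gamma_2\in\Gamma$ whose images under $\rho$ generate a dense subgroup of $G$. The same then holds for every homomorphism $\Gamma\to\Aut(\mathfrak s)$ sufficiently close to $\rho$.

Choose a basis of $\mathfrak s$ which is a union of bases of the simple ideals and has rational structure constants. In this basis, $\operatorname{Hom}(\Gamma,\Aut(\mathfrak s))$ is the real zero set of polynomials with rational coefficients, and finitely many of them suffice. By Tarski's transfer principle, its points with real algebraic coordinates are dense in it. We may therefore assume that all matrices in $\rho(\Gamma)$ have algebraic entries.

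Let $\Lambda=\langle\gamma_1,\gamma_2\rangle$, and let $\mathfrak s_1$ be a simple ideal of $\mathfrak s$. Then $\Lambda$ preserves $\mathfrak s_1$, and acts on it through a dense subgroup of the connected compact simple group $H=\Aut(\mathfrak s_1)^0$. By Theorem \ref{gap}, $\Lambda$ has spectral gap in $H$. Put
$$W=(\mathfrak s\ox\IC)\oplus\IC^2,\qquad W_1=\mathfrak s_1\ox\IC.$$
Here $\Gamma$ acts through $\rho$ on the first summand of $W$, unitarily for the negative of the Killing form, and trivially on $\IC^2$. By Proposition \ref{projective}, the coarse assembly map of $\O_\Gamma(\IP(W))$ is not rationally injective. So (2) implies (3), and the counterexample is a linear action on a complex projective space.
\end{proof}

\end{document}
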